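\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prob}[theorem]{Problem}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Fn}{Fn}
\newcommand{\hfcw}{\mathrm{HFC}_{\mathrm w}}
\newcommand{\omg}{{\omega_1}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Alg}{\mathbb{A}}


\begin{document}
\title[A hereditarily Lindel\"of non-$D$-space in ZFC]{A 0-dimensional, hereditarily Lindel\"of non-$D$-space in ZFC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct in ZFC a 0-dimensional, Hausdorff, hereditarily Lindel\"of space that is not a $D$-space. Thus van Douwen's question has a negative answer without any additional axiom. The space is the union of two hereditarily $D$ subspaces. A second ZFC example has a Lindel\"of countable power and yields a Lindel\"of function space $C_p(T)$ that is not $D$. We also construct hereditarily Lindel\"of spaces that are not dually discrete: a Hausdorff one in ZFC, and an $\hfcw$ one under CH.
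\end{abstract}

\maketitle

\section{Introduction}

A \emph{neighbourhood assignment} on a space $X$ is a family $\{U_x:x\in X\}$ of open sets with $x\in U_x$. A \emph{kernel} of the assignment is a set $D\subseteq X$ with $\bigcup_{x\in D}U_x=X$. The space is a \emph{$D$-space} if every neighbourhood assignment has a closed discrete kernel \cite{vD}, and it is \emph{dually discrete} if every neighbourhood assignment has a discrete kernel. Van Douwen asked whether all regular Lindel\"of spaces are $D$-spaces. The question is often posed for hereditarily Lindel\"of spaces as well, and its history is surveyed in \cite{E,G,HM}.

Aurichi proved that Menger spaces are $D$-spaces \cite{A0}, so a counterexample has size at least the dominating number $\mathfrak d$. He also introduced the \emph{strongly $D$} spaces \cite{A}, in which the kernel can be chosen locally finite in the topology generated by the assignment. For $T_1$ spaces,
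\[
\text{strongly }D\ \Longrightarrow\ D\ \Longrightarrow\ \text{dually discrete}.
\]
Assuming $\diamondsuit$, Soukup and Szeptycki constructed a Hausdorff, hereditarily Lindel\"of non-$D$-space \cite{SSz1}, a Hausdorff non-$D$-space that is the union of two $D$-spaces \cite{SSz2}, and a regular, hereditarily Lindel\"of space that is not strongly $D$ \cite{SSz3}. Recently Tsaban \cite{T} obtained a regular, hereditarily Lindel\"of non-$D$-space from CH. He also announced that $\mathfrak d=\aleph_1$ suffices, even for an example whose countable power is Lindel\"of. He left open whether it is consistent that every regular, hereditarily Lindel\"of space is $D$.

\medskip

We show that it is not: there is a 0-dimensional, Hausdorff, hereditarily Lindel\"of non-$D$-space in ZFC (Theorem \ref{thm:main}). The same space shows in ZFC that a regular union of two $D$-spaces need not be $D$, which answers a question of Arhangel'skii \cite{Ar}. The construction occupies Section \ref{sec:constr}.

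The earlier constructions list in type $\omg$ the countable sets that have to be defeated. Our space is instead a tree with $\omg$ levels of size up to $\mathfrak c$, so one level has room for a witness against every closed discrete set below it. The diagonalisation against open covers is replaced by Moore's colouring from his solution of the L-space problem \cite{M}. As in \cite{SSz1,SSz3}, the neighbourhood assigned to a point contains everything below that point. Two further ingredients appear first in Tsaban's proof \cite{T}: the space is closed under truncation, and truncations provide the limit points that keep a closed discrete set from meeting every member of a suitable disjoint family of finite sets.

In Section \ref{sec:powers} we give a second ZFC example, whose countable power is Lindel\"of (Theorem \ref{thm:power}). It needs no colouring, and Lemmas \ref{lem:nbhd} and \ref{lem:schedule} together with that section form an elementary solution of van Douwen's problem. In Section \ref{sec:dd} we answer Problems 11 and 13 of \cite{SSz3}. There is in ZFC a Hausdorff, hereditarily Lindel\"of space that is not dually discrete, and under CH there is such an $\hfcw$ space (Theorem \ref{thm:dd}). We do not obtain a regular example of this last kind in ZFC. This and other open problems are collected in Section \ref{sec:prob}.

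\subsection{Notation and terminology}
$\Fn(I,2)$ is the set of finite partial functions from $I$ to $2$. If $a$ is a finite set of ordinals, $a(i)$ is its $i$th element in increasing order. We write $a<\gamma$ if every element of $a$ is below $\gamma$, and similarly $\gamma<a$. A \emph{model} is a countable elementary submodel of $H(\Theta)$, with $\Theta$ large and regular, that contains the objects constructed so far; see \cite{Do}. Separation axioms are assumed only where they are stated.

\section{The construction}\label{sec:constr}

This section is devoted to the main result.

\begin{theorem}\label{thm:main}
There is a 0-dimensional, Hausdorff, hereditarily Lindel\"of space of size at most $\mathfrak c$ that is not a $D$-space. Moreover, it is the union of two subspaces all of whose subspaces are strongly $D$.
\end{theorem}

We begin with a tree $P$ in which every point names a set of lower points. By recursion on $\alpha<\omg$, let
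\[
P_\alpha=\prod_{\xi<\alpha}\Alg_\xi ,
\]
and let $\Alg_\alpha$ be the Boolean algebra of subsets of $P_\alpha$ generated by the sets $\{x\in P_\alpha:x(\xi)=A\}$, where $\xi<\alpha$ and $A\in\Alg_\xi$. Thus $P_0=\{\emptyset\}$. By induction, $\Alg_\alpha$ is countable and $|P_\alpha|\le\mathfrak c$. Since $\Alg_\alpha$ separates the points of $P_\alpha$, every subset of a finite set $F\subseteq P_\alpha$ is the trace on $F$ of a member of $\Alg_\alpha$.

Put $P=\bigcup_{\alpha<\omg}P_\alpha$. The \emph{height} of $x\in P$ is $\hgt(x)=\dom(x)$, and $x\res\delta=x$ when $\delta\ge\hgt(x)$. For $X\subseteq P$ we write $X_\alpha$, $X_{<\alpha}$ and $X_{\le\alpha}$ for the sets of points of $X$ with the indicated heights. We call $X$ a \emph{subtree} if $x\res\delta\in X$ for all $x\in X$ and all $\delta$.

A \emph{condition below $\delta$} is a finite function $p$ such that $\dom(p)\subseteq\delta$ and $p(\xi)\in\Alg_\xi$ for $\xi\in\dom(p)$. Let $[p]=\{x\in P:p\subseteq x\}$. There are only countably many conditions below a given $\delta<\omg$, and they all belong to any model $M$ with $\delta\subseteq M$. We have $[p]\cap P_\alpha\in\Alg_\alpha$ for every $\alpha$, and this set is empty unless $\dom(p)\subseteq\alpha$.

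The set named by $y\in P$ is
\[
y^*=\bigcup_{\alpha<\hgt(y)}y(\alpha)\subseteq P_{<\hgt(y)}.
\]
Given a subtree $X$, define for $x\in X$ and $s\in\Fn(X,2)$
\[
U_x=\{y\in X:x\notin y^*\},\qquad
U_s=\bigcap_{s(x)=1}U_x\cap\bigcap_{s(x)=0}(X\setminus U_x).
\]
We give $X$ the topology with the clopen base $\{U_s:s\in\Fn(X,2)\}$. Since $X_{\le\hgt(x)}\subseteq U_x$, the sets $U_x$ form a neighbourhood assignment. A set $D\subseteq X$ fails to be a kernel exactly when $D\subseteq y^*$ for some $y\in X$.

This topology need not be $T_0$. Call two points of $X$ equivalent if they belong to the same sets $U_x$. Let $\widehat X\subseteq X$ contain exactly one point of each class, and let $\pi:X\to\widehat X$ send each point to its representative. Open sets are unions of classes, so $\pi$ is a continuous retraction. The subspace $\widehat X$ is 0-dimensional and Hausdorff.

\begin{lemma}\label{lem:nbhd}
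Let $X$ be a subtree, $w\in X_\delta$, and $W$ a neighbourhood of $w$. Then there is a finite $p\subseteq w$ with $[p]\cap X_{\le\delta}\subseteq W$.
\end{lemma}

\begin{proof}
Take $s$ with $w\in U_s\subseteq W$, and let $p$ be the restriction of $w$ to $\{\hgt(x):x\in\dom(s)\}\cap\delta$. Let $y\in[p]\cap X_{\le\delta}$ and $x\in\dom(s)$. If $\hgt(x)<\delta$, then $y(\hgt(x))=w(\hgt(x))$, so $y\in U_x$ if and only if $w\in U_x$. If $\hgt(x)\ge\delta$, then both points lie in $U_x$. Hence $y\in U_s$.
\end{proof}

The next notion records, in countably many steps, that a set is locally finite. For $X\subseteq P$ and $\beta<\omg$, an \emph{$X$-schedule below $\beta$} is a sequence $O_0\subseteq O_1\subseteq\cdots$ of subsets of $P_{<\beta}$ such that
\begin{enumerate}
\item[(S1)] $O_n\cap P_\alpha\in\Alg_\alpha$ for all $n<\omega$ and $\alpha<\beta$;
\item[(S2)] for all $\delta<\beta$ and $w\in X_\delta$ there are a finite $p\subseteq w$ and $n<\omega$ with $[p]\cap P_{<\delta}\subseteq O_n$.
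\end{enumerate}
This notion depends only on $X_{<\beta}$. If $\beta'<\beta$, then $(O_n\cap P_{<\beta'})_{n<\omega}$ is an $X$-schedule below $\beta'$.

\begin{lemma}\label{lem:schedule}
Let $X$ be a subtree and let $D\subseteq X_{<\beta}$ be a closed discrete subset of $\widehat X$. Then there is an $X$-schedule $(O_n)_{n<\omega}$ below $\beta$ with $D\cap\bigcup_nO_n=\emptyset$.
\end{lemma}

\begin{proof}
Consider the sets $[p]\cap P_{<\delta}$ that are disjoint from $D$, where $\delta<\beta$ and $p$ is a condition below $\delta$. There are countably many of them. Enumerate them, and let $O_n$ be the union of the first $n$. Then (S1) holds.

For (S2), let $\delta<\beta$ and $w\in X_\delta$. The $\pi$-preimage of a suitable neighbourhood of $\pi(w)$ is a neighbourhood of $w$ containing at most one point of $D$. By Lemma \ref{lem:nbhd}, there is a finite $p\subseteq w$ such that $[p]\cap P_{<\delta}$ contains at most one point of $D$. If it contains such a point $d$, extend $p$ inside $w$ by adding $\hgt(d)$ to its domain. Now $[p]\cap P_{<\delta}$ misses $D$, so it is one of the enumerated sets.
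\end{proof}

To choose the subtree we use Moore's oscillation function $\osc:[\omg]^2\to\omega$. It exists in ZFC and has the following two properties \cite[Section 4 and Proposition 7.13]{M}.
\begin{enumerate}
\item[(M1)] Let $\mc A\subseteq[\omg]^k$ be uncountable and pairwise disjoint, let $B\subseteq\omg$ be uncountable, and let $n<\omega$. Then there are $a\in\mc A$ and $\gamma^0,\dots,\gamma^{n-1}\in B$ such that, for all $m<n$ and $i<k$,
\[
a<\gamma^m\quad\text{and}\quad\osc(a(i),\gamma^m)=\osc(a(i),\gamma^0)+m.
\]
\item[(M2)] For each $\delta<\omg$, the set $\{\osc(\cdot,\gamma)\res\delta:\delta\le\gamma<\omg\}$ is countable.
\end{enumerate}
The following consequence is essentially in \cite{M}. We derive it in the form we need.

\begin{lemma}\label{lem:colour}
There is $c:[\omg]^2\to\omega\times\omega$ with the following properties.
\begin{enumerate}
\item[(a)] Let $k\ge1$, let $\mc A\subseteq[\omg]^k$ be uncountable and pairwise disjoint, and let $\chi:k\to\omega\times\omega$. Then there is $\varepsilon<\omg$ such that for every $\gamma\in[\varepsilon,\omg)$, some $a\in\mc A$ with $a<\varepsilon$ satisfies $c(a(i),\gamma)=\chi(i)$ for all $i<k$.
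\item[(b)] For each $\delta<\omg$, the set $\{c(\cdot,\gamma)\res\delta:\delta\le\gamma<\omg\}$ is countable.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix reals $\theta_\alpha$ $(\alpha<\omg)$ that, together with $1$, are linearly independent over $\mathbb Q$. Fix pairwise disjoint nonempty open arcs $I_v$ $(v\in\omega\times\omega)$ of $\mathbb T=\mathbb R/\mathbb Z$. For $\alpha<\gamma$, let $c(\alpha,\gamma)=v$ if $\osc(\alpha,\gamma)\theta_\alpha\in I_v$, and let $c(\alpha,\gamma)=(0,0)$ if there is no such $v$. Then (b) follows from (M2).

Suppose that (a) fails for $\mc A$ and $\chi$. By recursion on $\nu<\omg$, choose ordinals $\varepsilon_\nu,\gamma_\nu$ and $a_\nu\in\mc A$ so that
\[
a_\mu<\varepsilon_\nu\le\gamma_\nu<a_\nu\qquad(\mu<\nu)
\]
and $\gamma_\nu$ witnesses that $\varepsilon_\nu$ does not work. If $a_\mu<\gamma_\nu$, then $\mu<\nu$, and so $c(a_\mu(i),\gamma_\nu)\ne\chi(i)$ for some $i<k$.

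By Kronecker's theorem and the compactness of $\mathbb T^k$, for each $a\in\mc A$ there is $n<\omega$ such that every $u\in\mathbb T^k$ satisfies
\[
u+m\,(\theta_{a(i)})_{i<k}\in\prod_{i<k}I_{\chi(i)}\quad\text{for some }m<n.
\]
One $n$ works for uncountably many of the $a_\mu$. Apply (M1) to these sets, to $B=\{\gamma_\nu:\nu<\omg\}$ and to $n$, and take $u=(\osc(a(i),\gamma^0)\theta_{a(i)})_{i<k}$. We obtain $\mu$ and $\nu$ with $a_\mu<\gamma_\nu$ and $c(a_\mu(i),\gamma_\nu)=\chi(i)$ for all $i<k$, a contradiction.
\end{proof}

We can now define the space. Fix $c$ as in Lemma \ref{lem:colour} and enumerations $\Alg_\alpha=\{A^\alpha_j:j<\omega\}$, with repetitions allowed. By recursion on $\beta<\omg$, let $X_\beta$ consist of all $y\in P_\beta$ for which there are $\gamma\in[\beta,\omg)$ and an $X$-schedule $(O_n)_{n<\omega}$ below $\beta$ such that, for every $\alpha<\beta$,
\begin{equation}\label{eq:def}
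y(\alpha)=A^\alpha_j\cup(P_\alpha\setminus O_n),\quad\text{where }(j,n)=c(\alpha,\gamma).
\end{equation}
By (S1), every choice of $\gamma$ and of a schedule defines a point of $P_\beta$. Since schedules restrict to schedules, $X=\bigcup_{\beta<\omg}X_\beta$ is a subtree. Clearly $|X|\le\mathfrak c$. We shall show that $\widehat X$ satisfies Theorem \ref{thm:main}.

Both the hereditary Lindel\"of property and the decomposition come from the next proposition. It says that a model controls all of $X$ except one level.

\begin{prop}\label{prop:key}
Let $M$ be a model and $\delta=M\cap\omg$. There is a countable family $\mc N$ of subsets of $X$ with the following property. Whenever $s\in\Fn(X,2)$, $y\in U_s$ and $\hgt(y)\ne\delta$, there is $N\in\mc N$ such that $y\in N$ and
\begin{enumerate}
\item[$(\star)$] if $\mc S\subseteq\Fn(X,2)$ and $s\in\mc S\in M$, then $N\subseteq U_{s'}$ for some $s'\in\mc S\cap M$.
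\end{enumerate}
\end{prop}

\begin{proof}
The family $\mc N$ consists of sets of two kinds. The sets of the first kind are $[p]\cap X_\beta$, where $\beta<\delta$ and $p$ is a condition below $\beta$. They belong to $M$.

A set of the second kind is determined by a condition $p$ below $\delta$, a finite set $Q$ of conditions below $\delta$, a number $n<\omega$, and a function $t=c(\cdot,\gamma)\res\delta$ with $\gamma\ge\delta$. Write $[Q]=\bigcup_{q\in Q}[q]$. We let $N(p,Q,n,t)$ be the set of all $z\in[p]\cap X$ of height at least $\delta$ such that
\begin{equation}\label{eq:N}
z(\alpha)\cap[Q]=A^\alpha_j\cap[Q]\quad\text{whenever $\alpha<\delta$, $j<\omega$ and $t(\alpha)=(j,n)$}.
\end{equation}
By Lemma \ref{lem:colour}(b), $\mc N$ is countable.

Let $y\in U_s$. If $\hgt(y)<\delta$, then Lemma \ref{lem:nbhd} gives a set $N$ of the first kind with $y\in N\subseteq U_s$. As $N\in M$, $(\star)$ follows by elementarity.

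Suppose now that $\hgt(y)>\delta$, and let $\gamma$ and $(O_n)_{n<\omega}$ define $y$ as in \eqref{eq:def}. Put
\[
H=\{\hgt(x):x\in\dom(s)\},\qquad p=y\res(H\cap\delta),\qquad a=H\setminus\delta,\qquad k=|a|.
\]
For each $i<k$ choose $j_i<\omega$ so that, for all $x\in\dom(s)$ of height $a(i)$,
\[
s(x)=0\iff x\in A^{a(i)}_{j_i}.
\]
If $x\in\dom(s)$ has height at least $\delta$, then $x\res\delta\in X_\delta$. Since $\delta<\hgt(y)$, (S2) gives a finite $q_x\subseteq x\res\delta$ such that $[q_x]\cap P_{<\delta}$ is contained in some $O_n$. Let $Q$ be the set of these finitely many $q_x$, and fix $n$ with $[Q]\cap P_{<\delta}\subseteq O_n$. Let $t=c(\cdot,\gamma)\res\delta$ and $N=N(p,Q,n,t)$. Then $y\in N$ by \eqref{eq:def}.

To prove $(\star)$, let $s\in\mc S\in M$. Say that $s'\in\Fn(X,2)$ \emph{fits} $b\in[\omg]^k$ if every $x\in\dom(s')$ satisfies at least one of the following:
\begin{enumerate}
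\item[(i)] $\hgt(x)\in\dom(p)$, and $s'(x)=0$ if and only if $x\in p(\hgt(x))$;
\item[(ii)] $x\in[Q]$, $\hgt(x)=b(i)$ for some $i<k$, and $s'(x)=0$ if and only if $x\in A^{b(i)}_{j_i}$.
\end{enumerate}
Let $\mc A$ be the set of all $b\in[\omg]^k$ such that some member of $\mc S$ fits $b$. All parameters of this definition lie in $M$, so $\mc A\in M$. Also $a\in\mc A$, because $s$ fits $a$.

We claim that there is $b\in\mc A$ with $b\subseteq\delta$ and $t(b(i))=(j_i,n)$ for all $i<k$. If $k=0$, take $b=\emptyset$. Otherwise $\min a\ge\delta$, so by elementarity $\mc A$ has members above every countable ordinal. Hence $M$ contains an uncountable pairwise disjoint subfamily of $\mc A$. Apply Lemma \ref{lem:colour}(a) to this subfamily, with $\chi(i)=(j_i,n)$. By elementarity we may take $\varepsilon\in M$, so that $\varepsilon<\delta<\gamma$. The lemma then provides $b$.

Since $b\in\mc A\cap M$, some $s'\in\mc S\cap M$ fits $b$. Let $z\in N$ and $x\in\dom(s')$. In case (i), $z(\hgt(x))=p(\hgt(x))$. In case (ii), \eqref{eq:N} shows that $x\in z(b(i))$ if and only if $x\in A^{b(i)}_{j_i}$. In either case $x\in z^*$ if and only if $s'(x)=0$. Thus $N\subseteq U_{s'}$.
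\end{proof}

\begin{prop}\label{prop:HL}
$X$ is hereditarily Lindel\"of, and hence so is $\widehat X$.
\end{prop}

\begin{proof}
It is enough to show that every family of basic open sets has a countable subfamily with the same union. Given $\mc S\subseteq\Fn(X,2)$, take models $M_0,M_1$ containing $\mc S$ with $M_0\cap\omg\ne M_1\cap\omg$. Suppose that $y\in U_s$ with $s\in\mc S$. Then $\hgt(y)\ne M_i\cap\omg$ for some $i<2$, and Proposition \ref{prop:key} gives $s'\in\mc S\cap M_i$ with $y\in U_{s'}$. So the countable set $\mc S\cap(M_0\cup M_1)$ is as required.
\end{proof}

\begin{prop}\label{prop:notD}
$\widehat X$ is not a $D$-space.
\end{prop}

\begin{proof}
Consider the assignment $\{U_x\cap\widehat X:x\in\widehat X\}$, and let $D$ be closed discrete in $\widehat X$. By Proposition \ref{prop:HL}, $D$ is countable, so $D\subseteq X_{<\beta}$ for some $\beta<\omg$. Take an $X$-schedule below $\beta$ that avoids $D$, by Lemma \ref{lem:schedule}. Define $y\in X_\beta$ by \eqref{eq:def} from this schedule and $\gamma=\beta$. Then $D\cap P_\alpha\subseteq y(\alpha)$ for every $\alpha<\beta$, so $D\subseteq y^*$. Hence neither $y$ nor the equivalent point $\pi(y)\in\widehat X$ belongs to $\bigcup_{x\in D}U_x$.
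\end{proof}

\begin{prop}\label{prop:union}
If $Y\subseteq\widehat X$ and $\omg\setminus\{\hgt(y):y\in Y\}$ is stationary, then $Y$ is strongly $D$.
\end{prop}

\begin{proof}
Let $\{V_y:y\in Y\}$ be a neighbourhood assignment on $Y$, and choose $s_y\in\Fn(X,2)$ with $y\in U_{s_y}\cap Y\subseteq V_y$. Take a model $M$ that contains $Y$ and the maps $y\mapsto V_y$ and $y\mapsto s_y$, such that no point of $Y$ has height $M\cap\omg$. Enumerate the family from Proposition \ref{prop:key} as $\{N_i:i<\omega\}$.

We select a kernel by the usual greedy procedure (compare \cite{FS,G}), through finite sets $D_i\subseteq Y\cap M$. Let $D_0=\emptyset$. Given $D_i$, put
\[
R_i=Y\setminus\bigcup_{d\in D_i}V_d\in M.
\]
If some $d\in R_i\cap M$ satisfies $N_i\subseteq U_{s_d}$, let $D_{i+1}=D_i\cup\{d\}$ for one such $d$. Otherwise let $D_{i+1}=D_i$. Put $D=\bigcup_iD_i$.

Suppose that some $y\in Y$ belongs to every $R_i$. Let $N_i$ be the set given by Proposition \ref{prop:key} for $y$ and $s_y$. The family $\{s_d:d\in R_i\}$ belongs to $M$ and contains $s_y$. By $(\star)$ and elementarity, $N_i\subseteq U_{s_d}$ for some $d\in R_i\cap M$. So a point was added at step $i$, and $y\notin R_{i+1}$. This contradiction shows that $D$ is a kernel.

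Finally, each $y\in Y$ lies in $V_d$ for some $i$ and some $d\in D_i$. Points added later lie in $R_i$, so $V_d\cap D\subseteq D_i$ is finite.
\end{proof}

Fix a stationary, co-stationary set $S\subseteq\omg$, and split $\widehat X$ into the points with height in $S$ and those with height outside $S$. Proposition \ref{prop:union} applies to every subspace of either part. Together with Propositions \ref{prop:HL} and \ref{prop:notD}, this proves Theorem \ref{thm:main}.

\section{Powers and $D$-spaces}\label{sec:powers}

If we give up the hereditary Lindel\"of property, then another subtree of $P$ gives a counterexample with no appeal to Moore's theorem.

\begin{theorem}\label{thm:power}
There is a 0-dimensional, Hausdorff space of size at most $\mathfrak c$ that is not a $D$-space and whose countable power is Lindel\"of.
\end{theorem}

By recursion on $\beta<\omg$, let $Z_\beta$ consist of all $y\in P_\beta$ such that
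\begin{equation}\label{eq:Z}
\text{for all $\delta<\beta$ and $w\in Z_\delta$ there is a finite $p\subseteq w$ with $[p]\cap P_{<\delta}\cap y^*=\emptyset$.}
\end{equation}
Then $Z=\bigcup_{\beta<\omg}Z_\beta$ is a subtree. In this section $U_x$, $U_s$ and $\pi$ refer to $Z$. We show that $\widehat Z$ satisfies the theorem.

\begin{claim}\label{clm:power}
$Z^\omega$ is Lindel\"of, and hence so is its continuous image $\widehat Z^\omega$.
\end{claim}

\begin{proof}
A finite sequence $\vec s=(s_i)_{i<m}$ in $\Fn(Z,2)$ codes the basic open set of all $(y_i)_{i<\omega}$ with $y_i\in U_{s_i}$ for $i<m$. Let $\mc S$ be a set of codes for a cover of $Z^\omega$. Take models $M_0\in M_1\in\cdots$ containing $\mc S$, and let $\delta=\sup_n(M_n\cap\omg)$. We show that the codes in $\mc S\cap\bigcup_nM_n$ give a subcover.

Fix $(y_i)_{i<\omega}\in Z^\omega$. Since $Z$ is a subtree, there is $(s_i)_{i<m}\in\mc S$ with $y_i\res\delta\in U_{s_i}$ for all $i<m$. Choose $M=M_n$ so that, with $\eta=M\cap\omg$, neither a point $y_i$ $(i<m)$ nor a point of $\bigcup_{i<m}\dom(s_i)$ has height in $[\eta,\delta)$. Let $F$ be the set of points of $\bigcup_{i<m}\dom(s_i)$ of height at least $\delta$. If $x\in F\cap\dom(s_i)$, then $y_i\res\delta\in U_x$, so $s_i(x)=1$.

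For each $i<m$ there is $N_i\in M$ with $y_i\in N_i\subseteq Z$ and
\[
N_i\cap\bigcap_{x\in F}U_x\subseteq U_{s_i}.
\]
Indeed, if $\hgt(y_i)<\eta$, take $N_i=[p]\cap Z_{\hgt(y_i)}$ with $p$ given by Lemma \ref{lem:nbhd}. If $\hgt(y_i)\ge\delta$, take $N_i=[p]\cap Z$, where $p$ is the restriction of $y_i$ to $\{\hgt(x):x\in\dom(s_i)\}\cap\eta$.

For each $x\in F$ choose a finite $q_x\subseteq x\res\eta$ such that $[q_x]\cap P_{<\eta}$ is disjoint from $y_i^*$ for every $i<m$. For those $i$ with $\hgt(y_i)\ge\delta>\eta$, this is possible by \eqref{eq:Z}, because $x\res\eta\in Z_\eta$. For the other $i$, it suffices to put $\hgt(y_i)$ into $\dom(q_x)$. The finite set $Q=\{q_x:x\in F\}$ belongs to $M$.

By elementarity, $M$ contains a code $(s_i')_{i<m}\in\mc S$ and a finite set $F'\subseteq Z\cap\bigcup_{q\in Q}[q]$ such that
\[
N_i\cap\bigcap_{x\in F'}U_x\subseteq U_{s'_i}\qquad(i<m).
\]
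As $F'\subseteq M$, its points have height below $\eta$. So $F'\cap y_i^*=\emptyset$, and therefore $y_i\in U_{s_i'}$, for all $i<m$.
\end{proof}

\begin{claim}
$\widehat Z$ is not a $D$-space.
\end{claim}

\begin{proof}
Let $D$ be closed discrete in $\widehat Z$. By Claim \ref{clm:power} it is countable, so $D\subseteq Z_{<\beta}$ for some $\beta<\omg$. Take a $Z$-schedule $(O_n)_{n<\omega}$ below $\beta$ that avoids $D$, and an injection $e:\beta\to\omega$. Define $y\in P_\beta$ by
\[
y(\alpha)=P_\alpha\setminus O_{e(\alpha)}.
\]
Then $D\subseteq y^*$.

To verify \eqref{eq:Z}, let $\delta<\beta$ and $w\in Z_\delta$. Take $p\subseteq w$ and $n$ as in (S2), and extend $p$ inside $w$ so that its domain includes the finitely many $\alpha<\delta$ with $e(\alpha)<n$. If $x\in[p]$ has height $\alpha<\delta$, then $e(\alpha)\ge n$. Hence $x\in O_{e(\alpha)}$ and $x\notin y^*$. So $y\in Z$, and $\pi(y)\in\widehat Z\setminus\bigcup_{x\in D}U_x$.
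\end{proof}

This proves Theorem \ref{thm:power}.

\medskip

The example can be transferred to function spaces. A Tychonoff space $L$ is \emph{Sokolov} if for every sequence of closed sets $F_n\subseteq L^n$ $(n\ge1)$ there is a continuous $f:L\to L$ such that $f[L]$ has a countable network and $f^n[F_n]\subseteq F_n$ for all $n$. Here $f^n$ acts coordinatewise. Sokolov proved that if $L$ has this property and all its finite powers are Lindel\"of, then $C_p(C_p(L))$ is Lindel\"of \cite{So}; see also \cite{Tk}.

\begin{cor}
There is a Tychonoff space $T$ such that $C_p(T)$ is Lindel\"of but not a $D$-space. In particular, there is a Hausdorff, Lindel\"of topological group that is not a $D$-space.
\end{cor}

\begin{proof}
Let $T=C_p(\widehat Z)$. The space $\widehat Z$ embeds in $C_p(T)$ as a closed subspace, and closed subspaces of $D$-spaces are $D$. So it suffices to check that $\widehat Z$ is Sokolov.

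Given closed sets $F_n\subseteq\widehat Z^n$, let $G_n\subseteq Z^n$ be their preimages under $\pi^n$. Take a model $M$ containing $(G_n)_{n\ge1}$, put $\delta=M\cap\omg$, and let $r(y)=y\res\delta$. The map $r:Z\to Z$ is continuous, since $r^{-1}[U_x]$ is $U_x$ if $\hgt(x)<\delta$ and is $Z$ otherwise. By Lemma \ref{lem:nbhd}, the sets $[p]\cap Z_\beta$ with $\beta\le\delta$ form a countable network for its range.

Let $(y_i)_{i<n}\in G_n$, and let $W_i$ be a neighbourhood of $r(y_i)$. Lemma \ref{lem:nbhd} gives $N_i\in M$ with $y_i\in N_i$ and $N_i\cap Z_{<\delta}\subseteq W_i$. It has the form $[p]\cap Z_{\hgt(y_i)}$ if $\hgt(y_i)<\delta$, and $[p]\cap Z$ otherwise. By elementarity, $G_n\cap\prod_iN_i$ has a point in $M$, and this point lies in $\prod_iW_i$. Since $G_n$ is closed, we conclude that $r^n[G_n]\subseteq G_n$. Hence $f=\pi\circ r\res\widehat Z$ is as required.
\end{proof}

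\section{$\hfcw$ and dually discrete spaces}\label{sec:dd}

A set $X\subseteq2^\omg$ is \emph{$\hfcw$} if every uncountable pairwise disjoint $\mc F\subseteq[\omg]^k$ has a countable subfamily $\mc E$ with the following property: for each $b\in2^k$, all but countably many $x\in X$ satisfy $(x(a(i)))_{i<k}=b$ for some $a\in\mc E$. Such spaces are hereditarily Lindel\"of \cite[3.3]{J}. Soukup and Szeptycki proved that the stronger HFC property implies dual discreteness \cite{SSz3}. They asked whether $\hfcw$ does, and whether every hereditarily Lindel\"of $T_1$ space is dually discrete; see also \cite{O}.

\begin{theorem}\label{thm:dd}\mbox{}
\begin{enumerate}
\item[(a)] There is a Hausdorff space that is not dually discrete and whose finite powers are all hereditarily Lindel\"of and hereditarily separable.
\item[(b)] Under CH, there is an $\hfcw$ space that is not dually discrete.
\end{enumerate}
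\end{theorem}

In both parts we first obtain separability, regardless of which discrete sets are defeated during the construction. The next lemma then leads to the Lindel\"of property.

\begin{lemma}\label{lem:discrete}
Let $Y$ be a $T_1$ space, $k\ge1$, and $T\subseteq Y^k$ uncountable. Suppose that every coordinate projection is one-to-one on $T$ and that every co-countable subset of $T$ is separable. Then there is a countable $E\subseteq T$ such that, for all discrete $K_0,\dots,K_{k-1}\subseteq Y$, infinitely many $z\in E$ satisfy $z(i)\notin K_i$ for every $i<k$.
\end{lemma}

\begin{proof}
For $l\le k+1$, choose a countable dense subset $E_l$ of $T\setminus\bigcup_{l'<l}E_{l'}$, and let $E=\bigcup_{l\le k+1}E_l$. By induction on $l$, the Cantor--Bendixson derivative $E^{(l)}$ contains $E_l\cup\dots\cup E_{k+1}$. So $E^{(k+1)}\ne\emptyset$.

On the other hand, a $T_1$ space that is the union of $l$ discrete subspaces has empty $l$th derivative. This follows by induction, since each point has a punctured open neighbourhood that is the union of $l-1$ discrete subspaces.

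Each set $\{z\in E:z(i)\in K_i\}$ is discrete, because it maps continuously and injectively into $K_i$. If these $k$ sets covered all but finitely many points of $E$, then $E$ would be the union of $k+1$ discrete subspaces, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dd}(a)]
Partition $\mathbb R$ into sets $R_\alpha$ $(\alpha<\omg)$ of size $\mathfrak c$. We define $Y_\alpha\subseteq R_\alpha$ and, for each $y\in Y_\alpha$, a countable set $K_y\subseteq Y_{<\alpha}=\bigcup_{\xi<\alpha}Y_\xi$. The topology of $Y=\bigcup_{\alpha<\omg}Y_\alpha$ will be generated by the Euclidean open sets together with the sets
\[
V_x=\{y\in Y:x\notin K_y\}\qquad(x\in Y).
\]
It is Hausdorff, and $x\in V_x$. If $x\notin Y_{<\alpha}$, then $Y_{<\alpha}\subseteq V_x$. So the subspace topology of $Y_{<\alpha}$ is known before stage $\alpha$. At that stage, choose $Y_\alpha$ and the sets $K_y$ so that $\{K_y:y\in Y_\alpha\}$ is the family of all countable discrete subspaces of $Y_{<\alpha}$. There are at most $\mathfrak c$ of these.

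Fix $n\ge1$, and let $y_\xi\in Y^n$ $(\xi<\omg)$ have basic neighbourhoods
\[
W_\xi=B_\xi\cap\prod_{j<n}\ \bigcap_{x\in F_\xi^j}V_x,
\]
where $B_\xi$ is a rational box and each $F_\xi^j$ is finite. Passing to an uncountable subsequence, we may assume that $B_\xi$ is constant and that, for each $j$, the sets $F_\xi^j$ have constant size and form a $\Delta$-system with root $F^j$. List the sets $F^j_\xi\setminus F^j$ $(j<n)$ one after another as a tuple $z_\xi\in Y^k$, and let $j(i)$ be the block containing position $i$. Each map $\xi\mapsto z_\xi(i)$ is one-to-one, and for all $\xi,\eta<\omg$,
\begin{equation}\label{eq:dd}
y_\eta\in W_\xi\iff z_\xi(i)\notin K_{y_\eta(j(i))}\text{ for every }i<k.
\end{equation}

The sets $K_{y_0(j)}$ are countable, so $y_0\in W_\xi$ for all but countably many $\xi$. Thus $Y^n$ has no left-separated sequence of length $\omg$. This shows that every finite power of $Y$ is hereditarily separable.

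We next find $\xi<\eta$ with $y_\eta\in W_\xi$. This is immediate if $k=0$. Otherwise apply Lemma \ref{lem:discrete} to $\{z_\xi:\xi<\omg\}$, and choose $\eta$ above the indices of all members of $E$. The sets $K_{y_\eta(j(i))}$ are discrete, so the lemma and \eqref{eq:dd} give the required $\xi$. Thus $Y^n$ has no right-separated sequence of length $\omg$, and it is hereditarily Lindel\"of.

Finally, every discrete $D\subseteq Y$ is countable, so $D=K_y$ for some $y\in Y$. Then $y\notin\bigcup_{x\in D}V_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dd}(b)]
We combine the standard CH constructions of strong HFD and HFC spaces (see \cite{J}). Let $J=[\omega,\omg)$. By CH there are two sequences as follows.
\begin{itemize}
\item $(C_\alpha)_{\alpha\in J}$ lists each countable subset of $J$ uncountably often, and $C_\alpha\subseteq\alpha$.
\item $(\mc F_\beta)_{\beta\in J}$ lists all countably infinite pairwise disjoint subfamilies of $[J]^k$, for all $k\ge1$, and $\bigcup\mc F_\beta\subseteq\beta$. We allow $\mc F_\beta=\emptyset$ as a filler and ignore such $\beta$. Let $k_\beta$ be the size of the members of $\mc F_\beta$.
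\end{itemize}

We construct points $x_\alpha\in2^\omg$ for $\alpha\in J$. At stage $\alpha$ we define $x_\alpha\res(\alpha+1)$ and the values $x_\xi(\alpha)$ for $\xi\in J\cap\alpha$. Let $D_\alpha=C_\alpha$ if $\{x_\xi\res\alpha:\xi\in C_\alpha\}$ is discrete in $2^\alpha$, and let $D_\alpha=\emptyset$ otherwise. We require the following.
\begin{enumerate}
\item $x_\alpha\res\omega\ne x_\xi\res\omega$ for $\xi\in J\cap\alpha$, $x_\alpha(\alpha)=1$, and $x_\alpha$ vanishes on $D_\alpha$.
\item If $\beta\in J\cap\alpha$ and infinitely many members of $\mc F_\beta$ are disjoint from $D_\alpha$, then each $b\in2^{k_\beta}$ equals $(x_\alpha(a(i)))_{i<k_\beta}$ for some $a\in\mc F_\beta$.
\item If $\beta\in J\cap\alpha$, $G\subseteq(\beta,\alpha]$ is finite and $\sigma:k_\beta\times G\to2$, then infinitely many $a\in\mc F_\beta$ satisfy $x_{a(i)}(\gamma)=\sigma(i,\gamma)$ for all $(i,\gamma)\in k_\beta\times G$.
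\end{enumerate}
Condition (2) imposes countably many requirements on $x_\alpha\res(J\cap\alpha)$. Meet them one at a time, each with a set $a$ disjoint from $D_\alpha$ and from the sets already used, and let the remaining values be $0$.

For (3) we may assume that $\alpha\in G$. By induction, infinitely many members of $\mc F_\beta$ realise $\sigma$ on $G\cap\alpha$. So the values $x_\xi(\alpha)$ can be chosen in the same way, by treating each of the countably many triples $(\beta,G,\sigma)$ infinitely often with a fresh set $a$.

Let $X=\{x_\alpha:\alpha\in J\}$. For an uncountable pairwise disjoint $\mc F\subseteq[J]^k$, put
\[
z_a=(x_{a(i)})_{i<k}\quad(a\in\mc F),\qquad T_{\mc F}=\{z_a:a\in\mc F\}\subseteq X^k.
\]
We show that $T_{\mc F}$ is separable. Take a model $M$ containing $\mc F$, and let $\delta=M\cap\omg$. Let $a\in\mc F\setminus M$, and let $G\subseteq\omg$ be finite. The family of all $a'\in\mc F$ with $x_{a'(i)}\res(G\cap\delta)=x_{a(i)}\res(G\cap\delta)$ for all $i<k$ belongs to $M$. It is infinite, since it contains $a\notin M$. So it includes an infinite $\mc F_\beta$ with $\beta<\delta$. By (3), some $a'\in\mc F_\beta\subseteq M$ also satisfies $x_{a'(i)}\res(G\setminus\delta)=x_{a(i)}\res(G\setminus\delta)$ for all $i<k$. Hence $T_{\mc F}\cap M$ is dense in $T_{\mc F}$.

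The same holds for every uncountable subfamily of $\mc F$, so Lemma \ref{lem:discrete} applies to $T_{\mc F}$. The resulting countable set is indexed by some $\mc F_\beta\subseteq\mc F$. For every $\alpha$, the set $\{x_\xi:\xi\in D_\alpha\}$ is discrete in $X$, so infinitely many members of $\mc F_\beta$ are disjoint from $D_\alpha$. By (2), every $x_\alpha$ with $\alpha>\beta$ realises every pattern on some member of $\mc F_\beta$. A pairwise disjoint subfamily of $[\omg]^k$ has only countably many members meeting $\omega$, so this proves that $X$ is $\hfcw$.

Assign to $x_\xi$ the neighbourhood $\{x\in X:x(\xi)=1\}$. If $\{x_\xi:\xi\in C\}$ is discrete, then $C$ is countable, and $\{x_\xi\res\alpha:\xi\in C\}$ is discrete for all large $\alpha$. So $C=D_\alpha$ for some $\alpha$. By (1), $x_\alpha$ lies in none of the neighbourhoods assigned to the points $x_\xi$ with $\xi\in C$.
\end{proof}

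\section{Open problems}\label{sec:prob}

Theorem \ref{thm:dd} gives regularity only under CH, which leaves the following question.

\begin{prob}
Is there, in ZFC, a regular (hereditarily) Lindel\"of space that is not dually discrete?
\end{prob}

The least size of a regular Lindel\"of non-$D$-space lies between $\mathfrak d$ and $\mathfrak c$, by \cite{A0} and Theorem \ref{thm:main}. According to the announcement in \cite{T}, it equals $\mathfrak d$ when $\mathfrak d=\aleph_1$.

\begin{prob}
Is there, in ZFC, a regular (hereditarily) Lindel\"of non-$D$-space of size $\mathfrak d$?
\end{prob}

We also do not know whether Theorems \ref{thm:main} and \ref{thm:power} can be witnessed by a single space, or by first countable spaces.

\begin{prob}
Is there, in ZFC, a regular non-$D$-space $X$ such that
\begin{enumerate}
\item[(a)] $X$ is hereditarily Lindel\"of and $X^\omega$ is Lindel\"of, or
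\item[(b)] $X$ is first countable and Lindel\"of?
\end{enumerate}
\end{prob}

\end{document}
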